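\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage[alwaysadjust]{paralist}
\usepackage[capitalize]{cleveref}
\numberwithin{equation}{section}

\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{thm}[equation]{Theorem}
\theoremstyle{definition}
\newtheorem{rems}[equation]{Remarks}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\H{\mathbb H}
\def\ve{\varepsilon}
\def\vf{\varphi}
\def\B{\mathcal B}
\def\K{\mathcal K}
\newcommand{\osc}{\operatorname{osc}}

\begin{document}

\title{Small cuspidal eigenvalues and the genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Otal and Rosas conjectured that a hyperbolic surface of finite area and genus $g\ge2$
has at most $2g-3$ cuspidal eigenvalues $\le1/4$, whatever the number $n$ of its cusps.
We show that, for any $\lambda<1/4$, there are at most $C(\lambda)(2g-2)$
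cuspidal eigenvalues $\le\lambda$, where $C(\lambda)$ depends only on $\lambda$
and tends to $1$ as $\lambda\to0$.
For $\lambda=1/4$ and fixed genus, we improve the known bound $2g-3+n$ to $O(\log^4n)$.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $S$ be a hyperbolic surface of type $(g,n)$.
By this we mean that $S$ is complete, has finite area,
and is obtained from a closed, connected, orientable surface $\bar S$ of genus $g$
by deleting $n$ points, the \emph{punctures}.
An eigenvalue of the Laplacian $\Delta\ge0$ of $S$ is \emph{small} if it is at most $1/4$.
In the closed case, Buser proved that there are at most $4g-2$ small eigenvalues,
that at most $2g-2$ of them lie below a universal constant,
and that $2g-2$ of them can be as close to $0$ as one likes; see \cite{Bu1} and \cite[Section 8.1]{Bu2}.
Otal and Rosas then obtained the optimal bound
\begin{equation}\label{otro}
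  -\chi(S)=2g-2+n
\end{equation}
for the number of small eigenvalues of a surface of type $(g,n)$ \cite[Th\'eor\`eme 2]{OR}.
Ballmann, Matthiesen, and Mondal extended their theorem
to arbitrary complete Riemannian metrics on surfaces of finite type \cite{BMM1,BMM2}.

For $n\ge1$, the eigenfunctions come in two kinds.
The \emph{cusp forms} are the square integrable eigenfunctions
whose means over the horocycles about the punctures vanish.
Their eigenvalues are called \emph{cuspidal}.
The remaining eigenvalues come from poles of Eisenstein series and are called \emph{residual}.
We write $N(\lambda)$ for the number of cuspidal eigenvalues $\le\lambda$, counted with multiplicity.

There is evidence that small cuspidal eigenvalues do not feel the punctures.
Huxley \cite{Hu} and Otal \cite[Proposition 2]{Ot} showed that there are none if $g\le1$,
and Otal showed that each of them has multiplicity at most $2g-3$ if $g\ge2$ \cite[Proposition 3]{Ot}.
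Otal and Rosas \cite{OR} conjectured that
\begin{equation}\label{conj}
  N(1/4)\le2g-3
\end{equation}
for all $g\ge2$ and $n\ge1$.
Mondal confirmed this near a certain stratum of the boundary of the moduli space \cite{Mo2}.
The conjecture is the motivation behind recent work of Ballmann, Mondal, and Polymerakis \cite{BMP},
where it is recorded as open.
As far as we know, the best published bound valid for all surfaces is $N(1/4)\le2g-3+n$, which comes from \eqref{otro},
and it was not known for any $\lambda>0$ and $g\ge2$ whether $N(\lambda)$ stays bounded as $n$ grows.
Such a bound has to distinguish between the two kinds of eigenvalues.
Indeed, by a theorem of Hide and Thomas, there is a constant $b>0$ such that
\emph{every} surface with $n>g$ has at least $b(2g-2+n)$ eigenvalues below $1/4$ \cite[Theorem 1.3]{HT}.

Our main result establishes the conjecture up to a constant factor on each interval $[0,\lambda]$ with $\lambda<1/4$.
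In all statements, $S$ is of type $(g,n)$ with $g\ge2$ and $n\ge1$.

\begin{thm}\label{main}
There is a universal constant $C$ such that
\begin{equation*}
  N(\lambda)\le\frac{C(g-1)}{(1/4-\lambda)^2}
  \quad\text{for all $0\le\lambda<1/4$.}
\end{equation*}
\end{thm}

Equivalently, the $j$-th cuspidal eigenvalue is at least $1/4-C\sqrt{g/j}$ for a universal $C$,
no matter how many cusps there are.
At the lower end of the spectrum, we obtain the factor predicted by \eqref{conj}.

\begin{thm}\label{low}
There is a universal constant $0<c<1/4$ such that
\begin{equation*}
  N(\lambda)\le\big(1+e^{-c/\sqrt\lambda}\big)(2g-2)
  \quad\text{for all $0<\lambda\le c$.}
\end{equation*}
In particular, $N(\lambda)\le2g-2$ for $\lambda\le(c/\log2g)^2$.
\end{thm}

To state our result for the full interval $[0,1/4]$, set $\nu=-\chi(S)$.
Let $k$ be the number of non-trivial free homotopy classes of unoriented loops in $\bar S$
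which contain a simple closed geodesic of $S$ of length $<1/\nu$.
Such geodesics are pairwise disjoint, and so $k\le3g-3$.

\begin{thm}\label{edge}
There is a universal constant $C$ such that
\begin{equation*}
  N(1/4)\le C\,16^k(g-1)\log^4\nu.
\end{equation*}
\end{thm}

Thus $N(1/4)=O(\log^4n)$ for fixed $g$, without any assumption on the geometry of $S$.
Comparing with the theorem of Hide and Thomas quoted above, we arrive at the following consequence.

\begin{cor}\label{resi}
There are universal constants $b>0$ and $C$ such that any surface of type $(g,n)$ with $n\ge C^g$
has at least $bn$ residual eigenvalues.
For fixed $g$ and $n\to\infty$, the proportion of cuspidal ones among the small eigenvalues
is $O(n^{-1}\log^4n)$, uniformly on the moduli space.
\end{cor}

For a result on the abundance of residual eigenvalues on random surfaces, see \cite[Theorem 14.7]{WL}.

\begin{rems}\label{rems}
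\begin{inparaenum}[1)]
\item
We do not prove \eqref{conj}.
In particular, we do not know whether $N(1/4)$ itself is bounded in terms of $g$ alone.
The powers of $1/4-\lambda$ and $\log\nu$ above are probably not the best that the method can give.

\item
For each $\lambda>0$, the factor $2$ in \cref{low} is optimal, and so is the linear growth in $g$ in \cref{main}.
To see this, take a surface of type $(h,2)$ with a pants decomposition along very short geodesics
such that one pair of pants contains both cusps.
Join the punctures by a simple arc in this pair of pants,
and let $S$ be the cyclic covering of degree $d$ defined by the intersection number with the arc.
Then $S$ is of type $(dh,2)$, and each of the other $2h-1$ pairs of pants lifts to $d$ copies.
The covering group rotates both cusps.
Hence the functions whose sums over the fibres vanish form a $\Delta$-invariant space
which is spanned by cusp forms.
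Buser's test functions on the lifted pairs of pants \cite{Bu1} now give $N(\lambda)\ge(d-1)(2h-1)$.
For $d=h$, this is $2g-3\sqrt g+1$.

\item
We have $k=0$ if the systole of $S$ is at least $1/\nu$,
for instance for all finite coverings of sufficiently large degree of a given surface.
Then the bound in \cref{edge} is linear in $g$ up to the logarithmic factor.
\end{inparaenum}
\end{rems}

The proofs in \cite{OR,BMM1,BMM2} apply a lemma of Borsuk--Ulam type, due to S\'evennec \cite{Se},
to the nodal domains of linear combinations of eigenfunctions.
For a single small cusp form, the topological observation behind the results of Huxley and Otal
is that no nodal domain can surround a puncture.
Its proof does not apply to linear combinations, and this is the obstacle to \eqref{conj} along these lines.
We use the observation only for individual cusp forms, and we make it quantitative.
An inequality in the style of Cheeger \cite{Chg} bounds the norm of a cusp form by the average
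topological complexity of its superlevel sets, measured in $\bar S$ (\cref{cheeger} and \cref{nodal}).
The superlevel sets depend on the cusp form.
However, a packing argument shows that the complexity of all subsurfaces at once is essentially
carried by one set $K$ whose area is of the order of $g$ (\cref{pack}).
Hence every cusp form with eigenvalue $\le\lambda$ has a definite part of its mass on $K$ (\cref{conc}),
and Bessel's inequality limits the number of orthonormal functions with this property.
For related uses of isoperimetric inequalities on subsurfaces, see \cite{Mo1,BMM3}.

The proof of \cref{main} is completed in \cref{secmain}.
Theorems \ref{low} and \ref{edge} need more control along short geodesics
and are proved in Sections \ref{seclow} and \ref{secedge}.

Throughout, $C$ and $c$ denote positive universal constants which may change from line to line.
Functions are real, $\|\cdot\|$ is the norm of $L^2(S)$,
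and $|X|$ and $|\partial X|$ denote area and length, respectively.

\section{Prerequisites from topology}\label{sectop}

Let $\Sigma$ be one of the surfaces $S$ and $\bar S$.
By a \emph{subsurface} we mean a compact one with piecewise smooth boundary.
It may be empty or disconnected.
We will use that a null-homotopic Jordan loop $\tau$ in $\Sigma$ bounds a unique closed disc $D_\tau$
and that two disjoint, homotopic Jordan loops which are not null-homotopic bound an annulus;
see the appendix of \cite{Bu2}.

Let $\tau$ be a boundary circle of a subsurface $X\subseteq\Sigma$.
If $\tau$ is not null-homotopic in $\Sigma$, set $s(\tau)=0$.
Otherwise set $s(\tau)=1$ if $X$ and $D_\tau$ lie on the same side of $\tau$,
and $s(\tau)=-1$ if they lie on opposite sides.
We call
\begin{equation}\label{defr}
  r_\Sigma(X)=-\chi(X)+\sum_{\tau\subseteq\partial X}s(\tau)
\end{equation}
the \emph{complexity} of $X$ in $\Sigma$, and we abbreviate $r=r_{\bar S}$.

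\begin{lem}\label{complex}
\begin{compactenum}[1)]
\item\label{add}
If $X_1\cap X_2$ is a union of common boundary circles (possibly empty),
then $r_\Sigma(X_1\cup X_2)=r_\Sigma(X_1)+r_\Sigma(X_2)$.
\item\label{fill}
Let $X$ be connected.
If $s(\tau)=1$ for some $\tau$, then $X\subseteq D_\tau$ and $r_\Sigma(X)=0$.
Otherwise the union $\hat X$ of $X$ with the discs $D_\tau$ for which $s(\tau)=-1$
is incompressible in $\Sigma$, and $r_\Sigma(X)=-\chi(\hat X)\ge0$.
\item\label{mono}
If $X\subseteq X'$, then $r_\Sigma(X)\le r_\Sigma(X')$.
\end{compactenum}
In particular, $0\le r(X)\le2g-2$, and $r_\Sigma(X)=0$ if $X$ lies in a disc or an annulus in $\Sigma$.
\end{lem}

\begin{proof}
The Euler characteristic is additive in the situation of \ref{add}),
and the two contributions of a common boundary circle to \eqref{defr} cancel.

In the first case of \ref{fill}), $X$ is the disc $D_\tau$ with $j\ge0$ holes,
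and $r_\Sigma(X)=-(1-j)+1-j=0$.
In the second case, the discs are pairwise disjoint and meet $X$ only in their boundaries.
Hence $r_\Sigma(X)=-\chi(\hat X)$.
No boundary circle of $\hat X$ is null-homotopic.
Therefore $\hat X$ is incompressible and not a disc.
It is not a sphere either, and so $\chi(\hat X)\le0$.

For \ref{mono}), we may shrink $X$ slightly so that it lies in the interior of $X'$.
Then \ref{add}) applies to $X$ and the closure of $X'\setminus X$,
and the latter has non-negative complexity, by \ref{add}) and \ref{fill}).
Finally, $r(\bar S)=2g-2$, and discs and annuli have complexity zero.
\end{proof}

We say that a Jordan loop in $S$ \emph{encloses punctures} if it is null-homotopic in $\bar S$, but not in $S$.
By \eqref{defr}, any subsurface $X\subseteq S$ satisfies
\begin{equation}\label{compare}
  |r_S(X)-r(X)|\le\#\{\tau\subseteq\partial X\mid\text{$\tau$ encloses punctures}\}.
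\end{equation}

Next we fix a thick-thin decomposition.
A \emph{thin part} $T$ of $S$ is either a \emph{cusp},
the closed neighborhood of a puncture bounded by the horocycle of length $2$,
or a \emph{collar}, the set $\{\ell\cosh\rho\le2\}$ about a simple closed geodesic of length $\ell<1/2$,
where $\rho$ is the signed distance to the geodesic.
The interiors of the thin parts are embedded and pairwise disjoint \cite[Sections 4.1 and 4.4]{Bu2}.
Each thin part has area at most $4$ and is foliated by \emph{circles},
namely horocycles or level curves of $\rho$.
We denote by $L$ the length of the circle through a given point.
Note that $|\nabla\log L|\le1$. Set
\begin{equation*}
  T(a)=\{x\in T\mid L(x)\le a\}
  \quad\text{and}\quad
  A_T=\{x\in T\mid1\le L(x)\le2\}.
\end{equation*}
Let $S_0$ be the complement of the interiors of all $T(1)$,
and let $S_1$ be the set of points at distance $\le3$ from $S_0$.
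There is a universal $0<\delta<1/10$ such that the injectivity radius is at least $10\delta$ on $S_1$.

Choose a maximal $\delta$-separated subset of $S_0$.
About each of its points, take a closed ball with radius in $(\delta,2\delta)$,
such that the boundary circles of these balls are in general position.
We obtain a finite family $\B$ of balls which covers $S_0$.
The center of $B\in\B$ is denoted by $x_B$.
By comparison of areas, the number of centers within distance $R$ of any point of $S$
is bounded in terms of $R$.
In particular, each ball meets at most $C$ others.

For $Y\subseteq\B$, we write $r(Y)$ for the complexity in $\bar S$ of the union of the balls in $Y$.
The boundary circles of the balls cut any $B\in\B$ into at most $C$ cells.
Hence adding $B$ to $Y$ changes the Euler characteristic of the union by at most $C$,
and it creates or destroys at most $C$ boundary circles. Thus
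\begin{equation}\label{lip}
  r(Y\cup\{B\})\le r(Y)+C.
\end{equation}

\begin{lem}\label{pack}
For any $0<\ve\le1$, there are a subset $\K\subseteq\B$ and a set $Z$ of at most $2g-2$ centers such that
\begin{compactenum}[1)]
\item\label{size}
$\#\K\le C(g-1)/\ve$;
\item\label{sparse}
$r(Y)\le\ve\,\#Y+C\,\#(Y\cap\K)$ for all $Y\subseteq\B$;
\item\label{near}
the center of each ball in $\K$ is joined to a point of $Z$ by a path in $S_1$ of length at most $C/\ve$.
\end{compactenum}
\end{lem}

\begin{proof}
Choose $Y_0\subseteq\B$ such that $r(Y_0)-\ve\,\#Y_0$ is maximal,
and let $\K$ consist of all balls which meet a ball of $Y_0$.
Comparison with the empty set gives $\ve\,\#Y_0\le r(Y_0)\le2g-2$, and \ref{size}) follows.

Given $Y\subseteq\B$, set $Y'=Y\setminus\K$.
The balls of $Y'$ are disjoint from those of $Y_0$, and so $r(Y_0\cup Y')=r(Y_0)+r(Y')$.
By the choice of $Y_0$, we must have $r(Y')\le\ve\,\#Y'$.
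Now \ref{sparse}) follows from \eqref{lip}.

Consider $Y_0$ as a graph in which two balls are adjacent if they meet, and let $Y_1$ be a component.
Removing $Y_1$ from $Y_0$ does not increase the maximized quantity.
Hence the integer $r(Y_1)$ is at least $\max\{1,\ve\,\#Y_1\}$.
Let $j=\lfloor1/\ve\rfloor$, and select a maximal subset of $Y_1$ with mutual graph distances $>2j$.
If more than one ball is selected, then their $j$-neighborhoods in $Y_1$ are disjoint
and have at least $j+1>1/\ve$ elements each.
In any case, at most $r(Y_1)$ balls are selected.
Let $Z$ consist of the centers of the balls selected in all components.
Then $\#Z\le r(Y_0)\le2g-2$, and each ball in $\K$ is at most $2j+1$ steps away from a selected one.
\end{proof}

Let $u$ be a continuous function on $S$ which is smooth where it does not vanish
and which tends to zero at the punctures.
By Sard's theorem,
\begin{equation*}
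  X_t(u)=\{x\in S\mid u(x)^2\ge t\}
\end{equation*}
is a subsurface for almost all $t>0$, and its complexity is monotonic in $t$.
For $B\in\B$, set
\begin{equation*}
  M_B(u)=\max\{u(x)^2\mid x\in S_0,\ d(x,x_B)\le2\}.
\end{equation*}

\begin{lem}\label{layer}
With $\ve$ and $\K$ as in \cref{pack}, we have
\begin{equation*}
  \int_0^\infty r(X_t(u))\,dt\le\ve\sum_{B\in\B}M_B(u)+C\sum_{B\in\K}M_B(u).
\end{equation*}
\end{lem}

\begin{proof}
Let $X=X_t(u)$ be a subsurface and $Y_t=\{B\in\B\mid M_B(u)\ge t\}$.
By \cref{pack}.\ref{sparse}, it suffices to show that $r(X)\le r(Y_t)$.

Add to $X$ those boundary circles of $S_0$ which it meets,
and let $X'$ be a subsurface which is a small neighborhood of the resulting set.
Then $X'$ meets no further boundary circle of $S_0$.
The added circles cut $X'$ into $X'\cap S_0$ and pieces which lie in thin parts.
The latter have complexity zero, and hence $r(X)\le r(X')=r(X'\cap S_0)$, by \cref{complex}.
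The boundary circles of $S_0$ have length $1$.
Hence, for $X'$ small enough, each point of $X'\cap S_0$ has distance $<1$ from $X\cap S_0$.
Any ball of $\B$ containing such a point belongs to $Y_t$.
We conclude that $r(X'\cap S_0)\le r(Y_t)$.
\end{proof}

\section{Prerequisites from analysis}\label{secana}

We start with a form of the classical isoperimetric inequality; compare with \cite[Chapter 1]{BZ}.

\begin{lem}\label{isop}
Any subsurface $X\subseteq S$ satisfies $|X|\le|\partial X|+2\pi r_S(X)$.
\end{lem}

\begin{proof}
We may assume that $X$ is connected.
Let $\Gamma$ be the image of $\pi_1(X)$ in $\pi_1(S)$, and lift $X$ to $\Gamma\backslash\H$,
where $\H$ is the hyperbolic plane.
If $r_S(X)=0$, then $\Gamma$ is trivial or infinite cyclic, by \cref{complex}.\ref{fill}.
Then it fixes a point at infinity, which we take to be $\infty$ in the upper half-plane.
The unit vector field $-y\partial_y$ is $\Gamma$-invariant and has divergence $1$.
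Hence $|X|\le|\partial X|$.

If $r_S(X)>0$, then $\Gamma=\pi_1(\hat X)$.
Hence $\Gamma\backslash\H$ is the union of expanding funnels and its convex core,
which has area $-2\pi\chi(\hat X)=2\pi r_S(X)$.
Let $d$ be the distance to the convex core.
The Lipschitz vector field $\tanh(d)\nabla d$ has length $<1$, vanishes on the core,
and has divergence $1$ outside of it.
Hence the part of $X$ outside the core has area at most $|\partial X|$.
\end{proof}

By a \emph{small cusp form} we mean a non-zero cusp form with eigenvalue $\lambda\le1/4$.
Let $f$ be one, and let $x\in S_1$.
The mean of $f$ over the ball $B(x,\delta)$ equals $f(x)$ times the mean
of the spherical function with eigenvalue $\lambda$ over a ball of radius $\delta$ about its center;
see \cite[Chapter 1]{Iw}.
The latter mean is positive and continuous in $\lambda\in[0,1/4]$. Therefore
\begin{equation}\label{mean}
  f(x)^2\le C\Big(\int_{B(x,\delta)}f\Big)^2\le C\int_{B(x,\delta)}f^2
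  \quad\text{for all $x\in S_1$.}
\end{equation}

On a thin part $T$, we write $f=f_0+f_1$, where $f_0$ is the mean of $f$ over the circles of $T$.
Both summands satisfy the eigenvalue equation, and $f_0=0$ if $T$ is a cusp.
We denote by $\|f\|_T$ the norm of $f$ in $L^2(A_T)$.
Estimates of the following kind are standard; compare with \cite[Section 3]{Mo2}.

\begin{lem}\label{thin}
Let $f$ be a small cusp form with eigenvalue $\lambda$ and $T$ be a thin part.
\begin{compactenum}[1)]
\item\label{high}
We have $|f_1|\le Ce^{-\pi/L}\|f\|_T$ on $T(1)$.
In particular, $f$ tends to zero at the punctures.
\item\label{zero}
If $T$ is a collar, then $|f_0|\le CL^{-1/2}\|f\|_T$ on $T(1)$.
Moreover, $f_0=\alpha\vf_\lambda(\rho)+\beta\psi_\lambda(\rho)$ with $\alpha,\beta\in\R$,
where $\vf_\lambda$ is even, $\psi_\lambda$ is odd, and both are positive for $\rho>0$.
\item\label{dead}
If $T$ is a collar about a geodesic of length $\ell$
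and $f$ has a zero on each of the circles $\rho=0$ and $\rho=1$,
then $|f_0|\le Ce^{-1/\ell}\|f\|_T$ on $T$.
\end{compactenum}
\end{lem}

\begin{proof}
Write the metric on $T$ as $(L/2\pi)^2(dx^2+d\theta^2)$ with $\theta\in\R/2\pi\Z$.
Then $|d(1/L)/dx|\le1/2\pi$.
Let $h(x)$ be the norm of $f_1(x,\cdot)$ in $L^2(d\theta)$.
By the eigenvalue equation and Wirtinger's inequality,
\begin{equation*}
  h''\ge\big(1-\lambda L^2/4\pi^2\big)h\ge h/4
\end{equation*}
wherever $h>0$. In particular, $h$ is convex.
If $T$ is a cusp, then $h$ is bounded, since otherwise it would grow at least linearly
and $f$ would not be square integrable.
Each component of $\{3/2\le L\le2\}$ contains a circle on which $h\le C\|f\|_T$.
A circle of length $L\le1$ has $x$-distance at least $2\pi(1/L-2/3)>2$ from these.
By the maximum principle, $h\le Ce^{-\pi/L}\|f\|_T$ within $x$-distance $1$ of such a circle.
Interior elliptic estimates in the coordinates $(x,\theta)$ yield \ref{high}).

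In a collar, we have $(\cosh\rho\,f_0')'=-\lambda\cosh\rho\,f_0$, where the prime refers to $\rho$.
Equivalently, $v=\sqrt L\,f_0$ solves
\begin{equation}\label{convex}
  v''=\Big(\frac14-\lambda+\frac1{4\cosh^2\rho}\Big)v.
\end{equation}
Hence $|v|$ is convex.
Each of the two components of $A_T$ has width at least $\log2$
and therefore contains a circle with $|v|\le C\|f\|_T$.
This gives the estimate in \ref{zero}).
Let $\vf_\lambda$ and $\psi_\lambda$ be the solutions of the equation for $f_0$
with $\vf_\lambda(0)=\psi_\lambda'(0)=1$ and $\vf_\lambda'(0)=\psi_\lambda(0)=0$.
For $\rho>0$, we get from \eqref{convex} that $\sqrt{\cosh\rho}\,\vf_\lambda\ge1$ and $\sqrt{\cosh\rho}\,\psi_\lambda\ge\rho$.
This completes the proof of \ref{zero}).

For $\rho>0$, the equation for $f_0$ now shows that $\vf_\lambda'\le0$ and $\psi_\lambda'\le1/\cosh\rho$.
Hence $|\vf_\lambda|\le1$ and $|\psi_\lambda|\le\pi/2$.
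The two circles in \ref{dead}) have length at most $\ell\cosh1<1$.
By \ref{high}) and the hypothesis, $|f_0|\le Ce^{-1/\ell}\|f\|_T$ on both of them.
Since $\psi_\lambda(1)\ge c$, a bound of the same form holds for $\alpha$ and $\beta$.
\end{proof}

We come to the inequality of Cheeger type.
It contains a logarithmic correction, as in Hardy's inequality, which keeps it meaningful for $\lambda=1/4$.
For $0<m\le|S|$, set
\begin{equation*}
  \eta(m)=\frac1{2+2\log(|S|/m)}.
\end{equation*}
Let $f$ be a small cusp form, $D$ be a union of nodal domains of $f$,
and $u$ be equal to $f$ on $D$ and to $0$ elsewhere.
For $x\in D$, set
\begin{equation*}
  m(x)=|\{y\in D\mid f(y)^2\ge f(x)^2\}|.
\end{equation*}
Since $f$ is real analytic and not constant, its level sets have measure zero.
Therefore $m$ maps the area measure of $X_t(u)$ to the Lebesgue measure of $[0,|X_t(u)|]$, for any $t>0$.

\begin{prop}\label{cheeger}
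If $\lambda$ is the eigenvalue of $f$, then
\begin{equation*}
  \int_D\Big(\frac14-\lambda+\eta(m)^2\Big)f^2\le2\pi\int_0^\infty r_S(X_t(u))\,dt.
\end{equation*}
\end{prop}

\begin{proof}
Write $X_t=X_t(u)$ and $\mu(t)=|X_t|$.
Multiply the eigenvalue equation by $\operatorname{sign}(f)(|f|-\sqrt t)$, integrate over $X_t$, and let $t\to0$.
This gives $\int_D|\nabla f|^2=\lambda\int_Df^2$.

Set $w=1/2+\eta\le1$. Since $m\eta'(m)=2\eta(m)^2$, we have
\begin{equation*}
  (mw)'=w^2+\tfrac14+\eta^2.
\end{equation*}
By what we said about $m$ and by Fubini's theorem,
\begin{equation*}
  \int_0^\infty w(\mu(t))\mu(t)\,dt
  =\int_0^\infty\!\int_{X_t}\big(w(m)^2+\tfrac14+\eta(m)^2\big)\,dt
  =\int_D\big(w(m)^2+\tfrac14+\eta(m)^2\big)f^2.
\end{equation*}
On the other hand, the coarea formula yields
\begin{equation*}
  \int_0^\infty w(\mu(t))|\partial X_t|\,dt
  =\int_D2w(m)|f||\nabla f|
  \le\int_D\big(\lambda+w(m)^2\big)f^2.
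\end{equation*}
Subtract, and use that $w(\mu(t))(\mu(t)-|\partial X_t|)\le2\pi r_S(X_t)$, by \cref{isop}.
\end{proof}

\section{Proof of \cref{main}}\label{secmain}

The next lemma is the place where the vanishing of the means over horocycles enters.
It is essentially the observation of Huxley \cite{Hu} and Otal \cite{Ot} mentioned in the introduction.
We include a proof which needs no information on the nodal set near the punctures.

\begin{lem}\label{nodal}
Let $f$ be a small cusp form.
\begin{compactenum}[1)]
\item\label{noloop}
No Jordan loop in $\{f\ne0\}$ encloses punctures.
Hence $r_S(X)=r(X)$ for all subsurfaces $X\subseteq\{f\ne0\}$.
\item\label{core}
Each nodal domain of $f$ contains a subsurface $X$ with $r(X)>0$.
\end{compactenum}
\end{lem}

\begin{proof}
Apply \cref{cheeger} to a single nodal domain.
The left hand side is positive.
Hence each nodal domain contains a connected subsurface $X$ with $r_S(X)>0$.
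Thus \ref{core}) follows from \ref{noloop}).

Suppose that a Jordan loop $\tau$ in $\{f\ne0\}$ encloses punctures.
Choose it such that the number of punctures in $D_\tau\subseteq\bar S$ is minimal.
Since $f$ is analytic and has vanishing means over horocycles, it takes both signs arbitrarily close to any puncture.
Hence $D_\tau$ contains a point where $f$ has the sign opposite to its sign along $\tau$.
The nodal domain of this point lies in the interior of $D_\tau$.
Let $X$ be a connected subsurface of it with $r_S(X)>0$.
Then $X$ is a disc with holes.
By minimality, each boundary circle of $X$ bounds a disc in $D_\tau$ which contains
either none or all of the punctures of $D_\tau$.
Therefore $X$ lies in a disc or an annulus in $S$, and $r_S(X)=0$.
This contradiction proves the first assertion of \ref{noloop}), and the second follows from \eqref{compare}.
\end{proof}

From now on, the function $m$ associated to a small cusp form refers to the choice $D=\{f\ne0\}$.
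The point of the following result is that $K$ does not depend on $f$.

\begin{prop}\label{conc}
For any $0<\ve\le1$, there is a set $K\subseteq S_1$ of area $|K|\le C(g-1)/\ve$
such that every small cusp form $f$, with eigenvalue $\lambda$, satisfies
\begin{equation*}
  \int_S\Big(\frac14-\lambda+\eta(m)^2\Big)f^2\le\ve\int_{S_1}f^2+C\int_Kf^2.
\end{equation*}
\end{prop}

\begin{proof}
Let $\K$ be given by \cref{pack} for a parameter $\ve'$,
and let $K$ be the union of the balls $B(x_B,3)$ with $B\in\K$.
By \cref{cheeger}, \cref{nodal}.\ref{noloop}, and \cref{layer}, the left hand side is at most
\begin{equation*}
  2\pi\ve'\sum_{B\in\B}M_B(f)+C\sum_{B\in\K}M_B(f).
\end{equation*}
By \eqref{mean}, we have $M_B(f)\le C\int_{B(x_B,3)}f^2$.
The balls $B(x_B,3)$ lie in $S_1$, have area at most $C$, and cover no point more than $C$ times.
The assertion follows if we take $\ve'=c\ve$ with $c$ small enough.
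\end{proof}

\begin{proof}[End of proof of \cref{main}]
Let $\lambda<1/4$ and $N=N(\lambda)$,
and let $f_1,\dots,f_N$ be orthonormal cusp forms with eigenvalues $\le\lambda$.
Apply \cref{conc} with $\ve=(1/4-\lambda)/2$. Then
\begin{equation*}
  \int_Kf_i^2\ge c\ve\quad\text{for all $i$.}
\end{equation*}
By the first inequality in \eqref{mean} and Bessel's inequality,
we have $\sum_if_i(x)^2\le C$ for all $x\in S_1$.
Integrating over $K$, we get $c\ve N\le C|K|\le C(g-1)/\ve$.
\end{proof}

\section{Proof of \cref{low}}\label{seclow}

We say that a collar is \emph{active} for a small cusp form $f$
if at least one of its circles $\rho=0$ and $\rho=1$ contains no zero of $f$.
Thus \cref{thin}.\ref{dead} applies to the collars which are not active.

\begin{lem}\label{active}
The core geodesic of an active collar is not null-homotopic in $\bar S$.
No three collars which are active for $f$ have core geodesics that are freely homotopic in $\bar S$, up to orientation.
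\end{lem}

\begin{proof}
The first assertion is immediate from \cref{nodal}.\ref{noloop}.
If the second failed, there would be two disjoint circles in different collars, homotopic in $\bar S$,
along which $f$ has one and the same sign.
They bound an annulus $A$ in $\bar S$.
Since they are not homotopic in $S$, there is a puncture in $A$.
Hence $A$ contains a point, and then a nodal domain, where $f$ has the opposite sign.
Since $r(A)=0$, this contradicts \cref{nodal}.\ref{core}.
\end{proof}

Fix $0<\lambda\le1/4$ and $0<a\le1/2$; we will specify them at the end.
The constants below depend on neither of them.
Let $E$ be the span of the cusp forms with eigenvalues $\le\lambda$, so that $N=N(\lambda)=\dim E$.
Any $f\in E$ satisfies
\begin{equation}\label{band}
  \|\nabla f\|^2\le\lambda\|f\|^2
  \quad\text{and}\quad
  \|\Delta f\|\le\lambda\|f\|.
\end{equation}
Let $\mathcal T$ consist of the cusps and of those collars
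whose core geodesics have length $<a$ and are null-homotopic in $\bar S$.
We show first that most of $E$ is nearly absent from these thin parts.

\begin{lem}\label{most}
There is a subspace $E'\subseteq E$ of codimension at most $Ce^{-2/a}N/\lambda$ such that
\begin{equation*}
  \sum_{T\in\mathcal T}\int_Tf^2\le2\lambda\|f\|^2\quad\text{for all $f\in E'$.}
\end{equation*}
\end{lem}

\begin{proof}
Consider the non-negative quadratic form $q(f)=\sum_{T\in\mathcal T}\int_Tf_0^2$ on $E$.
If $f\in E$ is an eigenfunction, then no collar in $\mathcal T$ is active for $f$, by \cref{active}.
Hence $q(f)\le Ce^{-2/a}\|f\|^2$, by \cref{thin}.\ref{dead}.
It follows that the trace of $q$ is at most $Ce^{-2/a}N$.
Therefore $q$ has at most $Ce^{-2/a}N/\lambda$ eigenvalues $>\lambda$.
Let $E'$ be spanned by the remaining eigenvectors of $q$.
By Wirtinger's inequality on the circles of $T$, we have $\int_Tf_1^2\le\int_T|\nabla f|^2$.
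Now use \eqref{band}.
\end{proof}

\begin{lem}\label{cut}
If $\ve$ and $\K$ are as in \cref{pack} and $f\in E'$, then
\begin{equation*}
  \frac12\|f\|^2\le\frac{C\sqrt\lambda}a\|f\|^2+2\pi\ve\sum_{B\in\B}M_B(f)+C\sum_{B\in\K}M_B(f).
\end{equation*}
\end{lem}

\begin{proof}
Choose a smooth function $\zeta\colon S\to[0,1]$ with $|\nabla\zeta|\le2$
which vanishes on $T(1)$ for all $T\in\mathcal T$ and equals $1$ outside the thin parts in $\mathcal T$.
Set $u=\zeta f$. By \eqref{band} and \cref{most},
\begin{equation*}
  \|f\|^2/2\le\|u\|^2\le\|f\|^2
  \quad\text{and}\quad
  \|\nabla u\|\le4\sqrt\lambda\,\|f\|.
\end{equation*}

Let $\tau$ be a boundary circle of $X_t=X_t(u)$ which encloses punctures.
We claim that $\tau$ has length at least $a$.
This is clear if $\tau$ is homotopic in $S$ to a simple closed geodesic of length $\ge a$.
Otherwise $\tau$ is homotopic in $S$ to the circles of some $T\in\mathcal T$.
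Lift $\tau$ to the cyclic quotient of $\H$ which corresponds to $T$.
Since $\tau$ avoids $T(1)$, the lift stays in the region where the circles have length $\ge1$.
Hence the length of $\tau$ is at least $1$, and the claim follows.

By \eqref{compare}, we get $r_S(X_t)\le r(X_t)+|\partial X_t|/a$. Hence
\begin{equation*}
  |X_t|\le(1+2\pi/a)|\partial X_t|+2\pi r(X_t),
\end{equation*}
by \cref{isop}.
Integrate over $t$.
The left hand side gives $\|u\|^2$, and the integral of $|\partial X_t|$ is at most $2\|u\|\|\nabla u\|$.
For the last term, we use \cref{layer} and $M_B(u)\le M_B(f)$.
\end{proof}

\begin{proof}[End of proof of \cref{low}]
For any smooth function $f$ and any $y\in S_1$,
interior elliptic estimates and the inequalities of Sobolev and Poincar\'e give
\begin{align*}
  \sup_{B(y,\delta)}f^2&\le C\int_{B(y,2\delta)}\big(f^2+(\Delta f)^2\big),\\
  \big(\osc_{B(y,\delta)}f\big)^2&\le C\int_{B(y,2\delta)}\big(|\nabla f|^2+(\Delta f)^2\big).
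\end{align*}
Let $f\in E'$.
By the first estimate and \eqref{band}, we have $\sum_{B\in\B}M_B(f)\le C\|f\|^2$.
We fix a universal $\ve$ such that the middle term on the right in \cref{cut} is at most $\|f\|^2/4$,
and we take $\K$ and $Z$ from \cref{pack}.

Suppose that $f$ vanishes on $Z$, and let $B\in\K$.
Any point at distance $\le2$ from $x_B$ is joined to $Z$ by a path in $S_1$ of length at most $C$.
Applying the second estimate along such paths, we obtain
\begin{equation*}
  M_B(f)\le C\int_{B(x_B,C)}\big(|\nabla f|^2+(\Delta f)^2\big).
\end{equation*}
The balls $B(x_B,C)$ have universally bounded overlap.
Hence $\sum_{B\in\K}M_B(f)\le C\lambda\|f\|^2$, by \eqref{band}, and \cref{cut} becomes
\begin{equation*}
  \tfrac14\|f\|^2\le C\big(\sqrt\lambda/a+\lambda\big)\|f\|^2.
\end{equation*}
Now choose $a=C_1\sqrt\lambda$ with a sufficiently large universal constant $C_1$.
For $\lambda$ below a universal constant, we have $a\le1/2$, and the last inequality forces $f=0$.
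Therefore $\dim E'\le\#Z\le2g-2$, and so
\begin{equation*}
  N\le2g-2+Ce^{-2/a}N/\lambda.
\end{equation*}
For $\lambda$ below a further universal constant, we have $Ce^{-2/a}/\lambda\le e^{-1/a}/2$.
We conclude that $N\le(1+e^{-1/a})(2g-2)$.
This is the first assertion of \cref{low}, and the second follows since $N$ is an integer.
\end{proof}

\section{Proof of \cref{edge}}\label{secedge}

Let $N=N(1/4)$. By \eqref{otro}, we have $N\le\nu$.
Hence we may assume that $\nu$ exceeds any given universal constant.
Set $a=1/\nu$, and call a thin part \emph{long} if it is a cusp or a collar about a geodesic of length $<a$.
Let $S'$ be the complement in $S$ of the interiors of the $T(a)$, where $T$ runs over the long thin parts.
Then $S'$ contains the $1$-neighborhood of $S_1$.

A cusp form with eigenvalue close to $1/4$ may have almost all of its mass in long collars.
For this reason, we normalize on $S'$ and not on $S$.
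Let $f_1,\dots,f_N$ be small cusp forms which are pairwise orthogonal in $L^2(S)$ and satisfy $\int_{S'}f_i^2=1$.
In particular,
\begin{equation}\label{ends}
  \sum_T\|f_i\|_T^2\le1.
\end{equation}

\begin{lem}\label{mass}
There is a set $K\subseteq S_1$ with $|K|\le C(g-1)\log^2\nu$
such that $\int_Kf_i^2\ge c\log^{-2}\nu$ for all $i$.
\end{lem}

\begin{proof}
Let $f$ be one of the $f_i$.
We have $f^2\le C$ on $S_0$, by \eqref{mean}.
On $S'\setminus S_0$, we have $a\le L\le1$, and hence $f^2\le C\nu$ there, by \cref{thin}.
For any $m_0>0$, the set $\{m\le m_0\}$ has area at most $m_0$.
Choosing $m_0=c/\nu$ with $c$ small enough,
we get that the integral of $f^2$ over $S'\cap\{m>m_0\}$ is at least $1/2$.
Since $|S|=2\pi\nu$, we have $\eta(m)\ge c/\log\nu$ on this set.
Therefore the left hand side in \cref{conc} is at least $c_1\log^{-2}\nu$, for a universal $0<c_1\le1$.
Apply \cref{conc} with $\ve=\frac12c_1\log^{-2}\nu$.
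\end{proof}

The restrictions of the $f_i$ to $S'$ need not be orthogonal.
We replace orthogonality by a one-sided condition, which holds for a definite proportion of them.

\begin{lem}\label{obtuse}
There is a subset $I\subseteq\{1,\dots,N\}$ with $\#I\ge16^{-k}N$ such that
\begin{equation*}
  \int_{S'}f_if_j\le\frac1\nu\quad\text{for all $i\ne j$ in $I$.}
\end{equation*}
\end{lem}

\begin{proof}
For a long collar $T$, let $\alpha_i(T)$ and $\beta_i(T)$ be the coefficients of $f_i$ in \cref{thin}.\ref{zero}.
Assign two signs $\sigma(T),\sigma'(T)=\pm1$ to each long collar, independently and uniformly at random.
Let $I$ be the set of those $i$ for which
\begin{equation*}
  \sigma(T)\alpha_i(T)\ge0\quad\text{and}\quad\sigma'(T)\beta_i(T)\ge0
\end{equation*}
for all long collars $T$ which are active for $f_i$.
By \cref{active}, there are at most $2k$ such collars.
Hence each $i$ belongs to $I$ with probability at least $16^{-k}$,
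and we may fix the signs such that $\#I\ge16^{-k}N$.

Let $i\ne j$ be in $I$ and $T$ be a long thin part.
With the decomposition from \cref{secana},
\begin{equation*}
  \int_{T(a)}f_if_j=\int_{T(a)}(f_i)_0(f_j)_0+\int_{T(a)}(f_i)_1(f_j)_1.
\end{equation*}
By \cref{thin}.\ref{high}, the second term is at most $Ce^{-\nu}\|f_i\|_T\|f_j\|_T$ in absolute value.
The first term vanishes if $T$ is a cusp.
If $T$ is a collar which is active for both $f_i$ and $f_j$, then the first term is non-negative.
Indeed, even and odd functions are orthogonal on $T(a)$,
the products of two $\vf$'s or two $\psi$'s are non-negative,
and so are $\alpha_i(T)\alpha_j(T)$ and $\beta_i(T)\beta_j(T)$.
In the remaining case, $T$ is a collar about a geodesic of length $\ell<1/\nu$
which is not active for one of the two functions.
By \cref{thin}.\ref{zero} and \ref{thin}.\ref{dead}, the first term is then bounded in absolute value by
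\begin{equation*}
  C\ell^{-1/2}e^{-1/\ell}\|f_i\|_T\|f_j\|_T\le Ce^{-\nu/2}\|f_i\|_T\|f_j\|_T.
\end{equation*}
Since $f_i$ and $f_j$ are orthogonal on $S$, we conclude from \eqref{ends} that
\begin{equation*}
  \int_{S'}f_if_j=-\sum_{T\text{ long}}\int_{T(a)}f_if_j\le Ce^{-\nu/2}\le\frac1\nu.\qedhere
\end{equation*}
\end{proof}

\begin{proof}[End of proof of \cref{edge}]
Let $I$ be as in \cref{obtuse}, and recall that $\#I\le\nu$.
If $\xi\in\R^I$ has non-negative entries, then
\begin{equation*}
  \int_{S'}\Big(\sum_{i\in I}\xi_if_i\Big)^2\le|\xi|^2+\frac1\nu\Big(\sum_{i\in I}\xi_i\Big)^2\le2|\xi|^2.
\end{equation*}
Splitting an arbitrary $\xi$ into its positive and negative parts, we get the same estimate with $4$ in place of $2$.
Thus the map $\xi\mapsto\sum\xi_if_i$ from $\R^I$ to $L^2(S')$ has norm at most $2$, and so does its adjoint.
For $x\in S_1$, apply the adjoint to the characteristic function of $B(x,\delta)\subseteq S'$.
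Together with \eqref{mean}, this gives
\begin{equation*}
  \sum_{i\in I}f_i(x)^2\le C\quad\text{for all $x\in S_1$.}
\end{equation*}
Integrating over the set $K$ from \cref{mass}, we obtain
\begin{equation*}
  c\,16^{-k}N\log^{-2}\nu\le C|K|\le C(g-1)\log^2\nu.\qedhere
\end{equation*}
\end{proof}

\end{document}
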